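\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf E}
\newcommand{\Prb}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{On the conductivity and the spectral type of\\ band matrices with discrete entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real symmetric block band matrices on $\Z^d$, $d\ge2$, whose entries are i.i.d.\ with an arbitrary finitely supported non-degenerate law, for instance random signs. The block size $W$ is large but fixed, and the volume is infinite. In an energy interval of length of order $\sqrt W$, which contains the whole support of the semicircle law, we prove that the Kubo conductivity is finite at almost every energy. For $d=2$ we prove that this interval contains no absolutely continuous spectrum.
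\end{abstract}

\section{Introduction}
Let $X$ be a real symmetric matrix with $W\times W$ blocks $X_{xy}$, $x,y\in\Z^d$, where $X_{xy}=0$ unless $|x-y|_1\le1$. The entries of the remaining blocks are independent up to symmetry and have a common law $\nu$. The block band matrix, or orbital model of Wegner \cite{We}, is the operator
\begin{equation}\label{model}
H_W=W^{-1/2}X\qquad\text{on }\ \ell^2(\Z^d;\mathbb C^W).
\end{equation}
For large $W$ its density of states is close to a semicircle law whose support does not depend on $W$.

According to the scaling theory \cite{AALR}, such an operator has no extended states if $d\le2$, while for $d\ge3$ it is a metal with a finite conductivity. For $d=1$ the states are predicted to extend over $W^2$ orbitals \cite{CMI,FM}. T.~Shcherbina \cite{S} proved the delocalized side of this prediction for the second mixed moment of the characteristic polynomials, and the localized side followed in \cite{SS}. The one-dimensional picture is now known for eigenvectors and eigenvalues as well \cite{YY,ER,Dr,FZ,GR}. For $d\ge2$, delocalization and quantum diffusion were proved in volumes limited by a function of $W$ \cite{DYYY,LY}. These results do not decide what happens at fixed $W$ in infinite volume.

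For the Anderson model with a uniformly distributed potential, the preprints \cite{O1,O2} establish absolutely continuous spectrum at weak disorder for $d\ge3$ and pure point spectrum at every disorder for $d=2$. The proof in \cite{O2} varies the potential at a site continuously, so the density of its law is essential. For discrete laws in $d\ge2$, localization has been proved near the spectral edges \cite{BK,DS,LLZ}, by methods which need an initial decay estimate that is not available in the bulk. We know of no earlier result which excludes bulk extended states, or bounds the bulk conductivity, for band matrices with discrete entries in $d\ge2$.

We assume that $\nu$ has finite support, with smallest point $a_-$ and largest point $a_+>a_-$. No centering is needed. Put
\[
\tau=(a_+-a_-)/2,\qquad \mathcal I_W=(-\tau\sqrt W,\ \tau\sqrt W).
\]
Up to a constant factor, the Kubo conductivity at energy $E$ and regularization $\eta$ is
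\begin{equation}\label{kubo}
\sigma(E,\eta)=\eta^2\sum_{x\in\Z^d}|x|^2\,\E\big\|(H_W-E-i\eta)^{-1}_{0x}\big\|_{\HS}^2 .
\end{equation}
It is of order $1/\eta$ for ballistic motion and of order one for diffusion. Our results are the following.

\begin{theorem}\label{t1}
Let $d\ge2$. There is $W_0=W_0(\nu,d)$ such that for every $W\ge W_0$ and Lebesgue almost every $E\in\mathcal I_W$
\[
\sup_{0<\eta\le1}\sigma(E,\eta)<\infty .
\]
\end{theorem}

\begin{theorem}\label{t2}
Let $d=2$ and $W\ge W_0(\nu,2)$. Almost surely, $H_W$ has no absolutely continuous spectrum in $\mathcal I_W$.
\end{theorem}

Thus the two-dimensional metal seen in \cite{DYYY,LY} does not produce absolutely continuous spectrum in infinite volume, whatever the discrete law is. We do not prove that the spectrum is pure point, or that the bound in Theorem \ref{t1} is integrable in $E$. Complex Hermitian matrices and small $W$ are not covered.

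The general plan is taken from \cite{O2}: one opens sparse absorbing ports, closes them with Cauchy variables, and follows the Dirichlet form of the scattering matrix along a hierarchy of densities. Two new inputs replace the continuous randomness. First, we find inside $H_W$ quasi-one-dimensional band matrices which are attached to the rest by a single vector. Each acts as a potential equal to a ratio of two characteristic polynomials. We show that this ratio can be made Cauchy distributed, with a precision far smaller than the probability of the construction. The tool for this is Zahl's Kakeya estimate for curves \cite{Z}. Second, we prove that a wave which is small at the ports is small everywhere, with only a polynomial loss.

Section 2 gives the scattering representation and states the result on Cauchy ports. Section 3 outlines the argument. The two inputs are proved in Section 4, and the theorems in Section 5. Section 6 contains the proofs of five auxiliary lemmas.

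\subsection{Notation}
\begin{itemize}
\item $n\le W$ is the largest multiple of $2^{4d+2}n_0$, where $n_0$ is the constant of Lemma \ref{reg}. We work with $H=X/(\tau n)$ and $E\in(-2,2)$. This covers $\mathcal I_W$, since $n\ge W/2$.
\item $V\subset\R^W$ consists of the vectors supported on the first $n$ coordinates with sum zero.
\item $\gamma=\sqrt{1-E^2/4}$, $\zeta=E/2-i\gamma$, and $\pi_E(d\xi)=\gamma\,d\xi/(\pi|\xi-\zeta|^2)$ is a Cauchy law.
\item $T_g(x)=1/(z-g-x)$ and $T=T_0$. We identify these maps with matrices of determinant one. For $z=E$ the map $T$ fixes $\zeta$, so it is a rotation of the circle $\R\cup\{\infty\}$ which preserves $\pi_E$.
\item $\operatorname{ch}(v,v')=|v-v'|(1+|v|^2)^{-1/2}(1+|v'|^2)^{-1/2}$ is the chordal distance.
\item $B_R(x)$ is a ball in the maximum norm, $H_B$ is the compression of $H$ to $B$, and $\|\psi\|_B$ is the norm of the restriction of $\psi$ to $B$. Also $\|\nabla f\|^2=\sum_{|x-y|_1=1}(f(x)-f(y))^2$.
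\item $q=10d$. Factors $C,c$ may depend on $\nu,d,W,E$, but not on the scales $k,R,\eta$. The exponents $C_*,C_0,C_1,C_2$ depend only on $d$.
\end{itemize}
We always discard the countably many $E$ which are eigenvalues of one of the finite matrices below, or for which $T$ has finite order.

\section{Scattering representation}
\subsection{Ports}
Let $K$ be a real symmetric operator, written in an orthonormal basis whose vectors are located at sites of $\Z^d$. We assume that $K$ is a diagonal operator plus a bounded nearest-neighbour one. Let $\cP$ be a set of basis vectors, called \emph{open roots}. For $\eta>0$ put
\[
G=(K+\zeta1_\cP-E-i\eta)^{-1},\qquad \Gamma=\eta+\gamma1_\cP .
\]
The resolvent identity gives the Ward identity
\begin{equation}\label{ward}
\operatorname{Im}G=G^*\Gamma G .
\end{equation}
In particular $\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1$. We place a \emph{port} of strength $\eta$ at every basis vector, and a further port of strength $\gamma$ at every open root. If $\gamma_a$ is the strength of the port $a$, then by (\ref{ward})
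\[
S_{ab}=\delta_{ab}+2i\sqrt{\gamma_a\gamma_b}\,G_{ab}
\]
is symmetric and unitary. For a real function $F$ on the ports define
\[
P_{ab}=|S_{ab}|^2,\qquad \cD(F)=\tfrac12\sum_{a,b}P_{ab}(F_a-F_b)^2 .
\]
A function on $\Z^d$ is regarded as a function on the ports through their locations. To \emph{close} a root means to replace its potential $\zeta$ by a real number $\xi$ and to remove its port of strength $\gamma$. The next lemma is the Cauchy case of the closing inequality of \cite{O2}; physically, an open root is a voltage probe \cite{Bu}.

\begin{lemma}\label{close}
Close any set of roots with independent variables of law $\pi_E$. The new form satisfies $\E\,\cD'(F)\le\cD(F)$.
\end{lemma}
\begin{proof}
For one root with port $x$, the rank one formula gives
\[
S'_{ab}=S_{ab}+S_{ax}S_{xb}\frac{u}{1-uS_{xx}},\qquad u=\frac{\xi-\zeta}{\xi-\bar\zeta}.
\]
The variable $u$ is uniform on the unit circle, so $\E P'_{ab}=P_{ab}+P_{ax}P_{xb}/(1-P_{xx})$. The weights $P_{xa}/(1-P_{xx})$, $a\ne x$, form a probability vector. Bounding the variance of $F$ by its mean square deviation from $F_x$, we get
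\[
\frac12\sum_{a,b\ne x}\frac{P_{ax}P_{xb}}{1-P_{xx}}(F_a-F_b)^2\le\sum_aP_{ax}(F_a-F_x)^2 .
\]
This is the claim for one root. In general, close the roots one at a time. The resolvents converge strongly since $\eta>0$, and Fatou's lemma applies.
\end{proof}

\subsection{Graphs hidden in the band matrix}
Call a $W\times W$ matrix \emph{regular with sum $s$} if all rows and columns of its upper left $n\times n$ corner sum to $s$, and all other entries equal $a_-$. Such a matrix commutes with the projection on $V$, and its action on $V^\perp$ depends only on $s$.

Fix $4d+2$ orthogonal vectors in $V$ whose first $n$ coordinates are $\pm1$. Two of them are called signal vectors. The others are denoted by $\theta_e,\theta'_e$, where $e$ runs over the $2d$ lattice directions. We use three kinds of prescribed blocks, all with entries $a_\pm$. Let $\bar a=(a_++a_-)/2$.
\begin{itemize}
\item A \emph{blank} block has all entries $a_-$. It vanishes on $V$.
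\item A \emph{link} is a regular block with corner entries $\bar a+\tau\theta(i)\tilde\theta(j)$, where $\theta,\tilde\theta$ are two of the fixed vectors, possibly equal. On $V$ it acts in $H$ as a unit hopping between the normalized vectors $\theta$ and $\tilde\theta$ at the two ends of the edge. It is \emph{idle} if it uses at each end the vector $\theta_e$ pointing along the edge.
\item A \emph{boundary block} $X_{yz}$, $y=z+e$, is defined by a set $Y\subset\{1,\dots,W\}$. For $j\le n$ its $(i,j)$ entry is $\bar a+\tau\theta_e(j)$ if $i\in Y$, and $\bar a+\tau\theta_e'(j)$ otherwise. The other entries are $a_-$. The only vectors of $V$ at $z$ that it couples to $y$ are $\theta_e$, coupled to $1_Y$, and $\theta'_e$, coupled to $1_{Y^c}$.
\end{itemize}
Suppose that in some region all diagonal blocks are blank and all edges carry links. By choosing the links we can realize the adjacency matrix of any lattice subgraph on the signal vectors. Unused edges get idle links, which form isolated pairs. The action on $V^\perp$ does not depend on the subgraph. That local symmetries can decouple states is familiar from quantum percolation \cite{CCFST}.

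Let $\Lambda$ be a box and $\partial\Lambda$ the set of its outer neighbours. A \emph{filling} of $\Lambda$ is a choice of all blocks $X_{xy}$ with $x\in\Lambda$ or $y\in\Lambda$, with the following properties.
\begin{enumerate}
\item The blocks inside $\Lambda$ are regular, with sums fixed in advance.
\item The edges leaving $\Lambda$ carry boundary blocks with $Y=\emptyset$, except for one edge $(y,z)$, where $Y=\{i\}$. The pair $(y,i)$ is the \emph{attachment}. The normalized vectors $\theta_e,\theta_e'$ of this edge are the two \emph{roots}, and those of the other boundary edges are \emph{stubs}. Their orthogonal complement in $\bigoplus_{z\in\Lambda}V$ is the \emph{core} $\cK$.
\item The stubs are coupled to nothing in $\Lambda$. Within $\Lambda$, each root is coupled only to one unit vector $o_j\in\cK$, $j=1,2$, with amplitude one. The vectors $o_1,o_2$ lie in orthogonal invariant subspaces of $H_\cK$.
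\end{enumerate}
By the Schur complement formula, at energy $E$ the core acts as the potentials
\[
v_j=\langle o_j,(E-H_\cK)^{-1}o_j\rangle
=\frac{\det(E-H_{\cK\ominus o_j})}{\det(E-H_\cK)}
\]
at the two roots.

A \emph{scheme} consists of numbers $\rho=\rho_k=e^{-ck}$, boxes $\Lambda_k$ of volume at most $Ck$ with prescribed sums, and laws $Q_{k,I}$ on their fillings. Here $I$ runs over some of the intervals $[j\rho,(j+1)\rho)$. We require that the attachment be uniformly distributed.

\begin{proposition}\label{cauchy}
Let $\alpha=10^{-4}$ and $M,\delta>0$. For $W\ge W_0(M,\delta,\nu,d)$ there is a countable collection of schemes with $Q_{k,I}\le\rho^{-\delta}\Prb$ for large $k$, having the following property. For almost every $E$, one of the schemes satisfies {\rm(a)} and {\rm(b)} for all large $k$, with $I\ni E$.
\begin{enumerate}
\item[(a)] The filling can be coupled with variables $\xi_1,\xi_2$ and with an event, on which we call the filling \emph{sound}, of probability at least $1-\rho^\alpha$. On this event $\operatorname{ch}(v_j,\xi_j)\le\rho^M$. Given soundness and the attachment, $\xi_1,\xi_2$ are independent with law $\pi_E$.
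\item[(b)] For all $\varphi\in\cK$,
$\|\varphi\|\le\rho^{-\delta}\big(\|(H_\cK-E)\varphi\|+|\varphi(o_1)|+|\varphi(o_2)|\big)$.
\end{enumerate}
\end{proposition}

\section{Sketch of the proofs}
By Proposition \ref{cauchy}, the matrix $H$ contains roots of density $\rho^\beta$, with $\beta$ small, whose potentials are Cauchy up to an error $\rho^M$, with $M$ large. The cores are long tubes. Their walls are prescribed, which costs a surface term in probability. Their interiors only have to be regular, which costs $o(W^2)$ per site. On the other hand, the ratio of characteristic polynomials, as a function of the energy, remembers $cW^2$ bits per site (Section 4.1). The Kakeya estimate turns this entropy into equidistribution at one typical energy (Sections 4.2 and 4.3).

Next we open these roots and show that waves are absorbed within a distance $\ell=\rho^{-C_0}$ (Sections 4.4 and 4.5). The exponent $C_0$ does not depend on $M$, so errors of size $\rho^M$ are harmless.

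We can then open a much sparser and more precise family of roots, and close the previous family by Lemma \ref{close}. The Dirichlet form grows only by summable errors. This gives Theorem \ref{t1}. In the plane a point has zero capacity, and this gives Theorem \ref{t2}.

\section{Preliminary results}
The \emph{value} of a matrix $K$ with a distinguished unit vector $o$ is $\langle o,(z-K)^{-1}o\rangle$. A new vertex joined to the distinguished vectors of disjoint matrices with values $x_j$ has value $T(\sum x_j)$.

\subsection{The entropy of a segment}
\begin{lemma}\label{reg}
For small $\epsilon_1>0$ there is $n_0$ such that for large $W$ and a suitable $s$ the events
\[
\{X_{xx}\text{ is regular with sum }s\},\qquad
\{X_{xy}\text{ is regular with sum $s$ and invertible on }V\}
\]
$(x\ne y)$ have probability at least $e^{-\epsilon_1W^2}$. Let $B$ be $X_{xy}|_V$ conditioned on the second event. Then $\operatorname{Tr}B^TB$ takes at most $W^{C(\nu)}$ values, and each value of $B^TB$ has probability at most $e^{-2c_0W^2}$, with $c_0=c_0(\nu)>0$.
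\end{lemma}

Let $\Omega_0$ be a finite set. Call $(\phi_x)\in V^{\Omega_0}$ \emph{generic} if
\[
\sum_x\big(|B_x\phi_x|^2-|B'_x\phi_x|^2\big)\ne0
\]
for all possible values $B_x,B_x'$ of $B$ such that some $B_x^TB_x-B_x'^TB_x'$ is not a multiple of the identity.

\begin{lemma}\label{gen}
Let $\phi_x^{(1)}\neq0$ and $\phi_x^{(j+1)}=B_x^{(j)}\phi_x^{(j)}$, with independent copies $B^{(j)}_x$ of $B$. The expected proportion of $j\le N$ for which $(\phi_x^{(j)})_x$ is not generic tends to zero as $N\to\infty$.
\end{lemma}

Both lemmas are proved in Section 6. We use them to build a \emph{segment}, which is a box with cross-section $[-10,u+10]^{d-1}$.

The segment contains a \emph{room} $[1,N]\times[1,u]^{d-1}$, whose blocks are independent and conditioned as in Lemma \ref{reg}. The rest of the segment is the \emph{wall}, made of links and blank diagonal blocks. Let $\Omega_0=[1,u]^{d-1}\cap4\Z^{d-1}$. In a slab in front of the room, of length independent of $N$, we realize a tree with root $o$ whose branches end at a signal vector of each site $(1,x)$, $x\in\Omega_0$. By adding zigzags we give all branches the same length $D_0$. All other edges between the room and the wall are blank. Let $g(z)$ be the value of the tree together with the room.

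Finally, a path, the \emph{spine}, runs along the segment inside the wall. Its first vertex is joined to $o$. After passing the room it may carry some leaves. If a matrix with value $x$ is attached to the end of the spine, the first vertex has value
\begin{equation}\label{Phi}
\Phi(x)=T_gT^{N'}\mathsf B(x),\qquad N'\ge N,
\end{equation}
where $\mathsf B$ is a word in $T$ and $T_{1/z}$. The three outer layers of the wall are left idle.

\begin{lemma}\label{letters}
Let $\epsilon>0$ and $W\ge W_0(\epsilon,\nu,d)$. For almost every $E_0\in(-2,2)$ there are a segment, a law $\mu$ on a set of rooms, called \emph{letters}, and $h>0$ such that:
\begin{enumerate}
\item[(i)] $\mu(\mathfrak a)$ is at most $e^{\epsilon h}$ times the probability of the room $\mathfrak a$ together with any given values of all the other blocks meeting the segment.
\item[(ii)] There are a complex disc $U$ centred at $E_0$ and a closed disc $\Delta$ of the Riemann sphere, symmetric about $\R$, such that for $z\in U$ every $\Phi_{\mathfrak a}$ maps $\Delta$ into its interior. Each $\Phi_{\mathfrak a}$ is $e^{\epsilon h}$-bi-Lipschitz for the chordal distance.
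\item[(iii)] The letters are divided into classes of mass at most $e^{-h}$. If $\mathfrak a,\mathfrak b$ are in different classes, and $x(z),x'(z)$ are zero or Stieltjes transforms of compactly supported probability measures, then $\Phi_{\mathfrak a}(x)\not\equiv\Phi_{\mathfrak b}(x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N\ge4D_0$. Put two rooms in the same class if the spectral measures of $o$ have the same moments up to order $3N/2$. By (\ref{Phi}), the expansion of $\Phi(x)$ at $z=\infty$ determines these moments, whatever $x$ is.

Condition on all blocks except those on the lines $[1,N]\times\{x\}$, $x\in\Omega_0$. Denote by $B^{(j)}_x$ the action on $V$ of the block of $H$ from $(j,x)$ to $(j+1,x)$. A path of length $D_0+j$ from $o$ to the layer $j+1$ must run along one of these lines. Hence the moment of order $2(D_0+j)$ is
\[
\|H^{D_0+j}o\|^2=\sum_{x\in\Omega_0}|B_x^{(j)}\phi_x^{(j)}|^2+\text{a function of }(B_x^{(i)})_{i<j},
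\]
with $\phi^{(j)}_x$ as in Lemma \ref{gen}. If $\phi^{(j)}$ is generic, the sum determines every $(B^{(j)}_x)^TB^{(j)}_x$ up to a multiple of the identity. By Lemma \ref{reg}, it then takes any given value with conditional probability at most $e^{-c_0W^2|\Omega_0|}$. For large $N$, with probability at least $3/4$ there are $N/4$ generic indices $j\le N/2$. Within this event every class has probability at most $e^{-c_0W^2|\Omega_0|N/4}$.

By Boole's identity, $\{E:|g(E)|>e^N\}$ has Lebesgue measure $2e^{-N}$. So for almost every $E_0$ and large $N$ we have $|g(E_0)|\le e^N$ with probability at least $3/4$. We condition on both events.

At $z=E_0$, the semigroup generated by $T$ and $T_{1/z}$ is unbounded. Otherwise its closure would be a compact group containing the unipotent matrix $T^{-1}T_{1/z}$. Since $T$ is an irrational rotation, there is a finite set of words $\mathsf B=T^i\mathsf B_0T^j$, with $\mathsf B_0$ of large norm, such that every $\mathsf A\in SL_2(\R)$ satisfies $|\operatorname{Tr}\mathsf{AB}|\ge3$ for one of them. By the pigeonhole principle we may condition further so that the same $\mathsf B$ works for all rooms.

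The matrices $\Phi_{\mathfrak a}(E_0)$ are now hyperbolic, with norm at most $Ce^N$. Conditioning once more, we may assume that they lie within $e^{-C_*N}$ of one another. They then contract a common disc $\Delta$, and so do the $\Phi_{\mathfrak a}(z)$ for $z$ near $E_0$. All these conditionings cost a factor $e^{C_*N}$ at most.

We may thus take $h=c(\nu,d)W^2u^{d-1}N$. The logarithm of the ratio in (i) is at most
\[
C(\nu,d)\big(\epsilon_1u^{d-1}+u^{d-2}\big)W^2N+C_*N+O(1),\qquad N\to\infty .
\]
Choose $\epsilon_1$ small, then $W$ and $u$ large, and finally $N$ large.
\end{proof}

\subsection{Values of a chain at a typical energy}
For a word $\mathbf w$ of $k$ letters, join the spines of the corresponding segments into a \emph{chain}. Its value is
\[
x_{\mathbf w}(z)=\Phi_{\mathbf w_1}\circ\dots\circ\Phi_{\mathbf w_k}(x_0(z)).
\]
Here $x_0$ is the value of a fixed end piece, with $x_0(z)\in\Delta$ on $U$. To get one, start from whichever of $0$, $1/z$ is not at $E_0$ the repelling fixed point of a letter $\mathfrak a_0$, apply this letter several times, and shrink $U$.

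In this subsection we use a real projective coordinate in which $\Delta$ is bounded. We let $U_0\ni E_0$ be a small real interval and $\mu_k=\mu^{\otimes k}$. The situation, an iterated system whose entropy exceeds its contraction, resembles that of \cite{HS}. However, we need scales far below the contraction scale.

We quote the main estimate of \cite[Section 1.4]{Z} in the case of polynomials. \emph{Fix a degree $r$, a bound on the coefficients, and $\varepsilon>0$. Let $s$ be small, and let $\mathcal F$ be a set of such polynomials with at most $t/s$ elements in each ball of $C^r[0,1]$ of radius $t\ge s$. If $f^s$ is the $s$-neighbourhood of the graph of $f$ over $[0,1]$, then}
\begin{equation}\label{zahl}
\Big\|\sum_{f\in\mathcal F}1_{f^s}\Big\|_{L^{1+1/r}}\le s^{-\varepsilon}(s|\mathcal F|)^{r/(r+1)} .
\end{equation}
In Section 6 we deduce the following.

\begin{lemma}\label{kak}
Let $\lambda$ be a probability measure on these polynomials which gives mass at most $Kt$ to each ball of radius $t\ge s$, where $K\ge1$. Then the set of $(E,f)$, $E\in[0,1]$, with
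\[
\lambda\{f':|f'(E)-f(E)|\le s\}>Ks^{0.99}
\]
has $dE\otimes\lambda$ measure at most $Cs^{1/(200r)}$.
\end{lemma}
Multiplying $s$ by a constant in the condition $|f'(E)-f(E)|\le s$ changes only the constants. So we may apply the lemma to functions which are polynomials up to $O(s)$.

\begin{lemma}\label{frost}
Let $\epsilon<1/200$. For almost every $E\in U_0$ there is $C(E)$ such that for every $k$ there is a set $\mathcal G$ of words with $\mu_k(\mathcal G)\ge1/2$ and
\begin{equation}\label{fr1}
\mu_k\{\mathbf w\in\mathcal G:x_{\mathbf w}(E)\in J\}\le C(E)|J|^{0.98}
\end{equation}
for all intervals $J$ with $|J|\ge e^{-hk}$.
\end{lemma}
\begin{proof}
Consider the differences $x_{\mathbf w}-x_{\mathbf w'}$, where the words have any lengths and their first letters are in different classes. They form a normal family on $U$. By Lemma \ref{letters}(iii) and the weak compactness of the spectral measures, no limit vanishes identically. Hence there are $m$ and $c$ such that at every point of $U_0$ one of the derivatives of order at most $m$ exceeds $c$. So every such difference exceeds $c|I'|^m$ somewhere on each interval $I'\subset U_0$.

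It follows that for any function $F$ on $I'$ and any $j\le k$
\begin{equation}\label{sep}
\mu_k\big\{\mathbf w:\ \sup_{I'}\operatorname{ch}(x_{\mathbf w},F)\le ce^{-\epsilon hj}|I'|^m\big\}\le e^{-hj}.
\end{equation}
Indeed, the first letters of all words in this set are in one class. Fix the first letter, apply $\Phi_{\mathbf w_1}^{-1}$, and use induction on $j$.

Fix $r>200m$ and let $s\ge e^{-hk}$. Divide $U_0$ into intervals $I'$ of length about $s^{1/r}$. After rescaling $I'$ to $[0,1]$, every $x_{\mathbf w}$ is a polynomial of degree $r$ up to $O(s)$. By (\ref{sep}) with $j=\lceil h^{-1}\log(1/s)\rceil$, balls of radius $cs^{0.01}$ have mass at most $s$. So Lemma \ref{kak} applies with $K=Cs^{-0.01}$. Outside a set of pairs $(E,\mathbf w)$ of measure $Cs^{1/(200r)}$, the $s$-neighbourhood of $x_{\mathbf w}(E)$ has mass at most $Cs^{0.98}$.

The maps $\Phi_{\mathfrak a}$ contract $\Delta$ uniformly. Therefore, for given $s$, the words longer than $C\log(1/s)$ can be replaced by their prefixes, and only $O(\log(1/s))$ lengths need to be considered. Apply Markov's inequality and the Borel--Cantelli lemma along dyadic $s$. For almost every $E$, the words which are exceptional at some $s<s_0(E)$ have mass at most $1/2$, for every $k$. This gives (\ref{fr1}).
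\end{proof}

\subsection{Proof of Proposition \ref{cauchy}}
Put $M'=2M+2$ and define $\rho$ by $\rho^{M'}=e^{-hk}$. Apply Lemma \ref{letters} with $\epsilon<\min(1/200,\ \delta/(13M'))$. Countably many intervals $U_0$ cover almost all of $(-2,2)$, so we work in one of them.

\textbf{Step 1. A law which depends only on $I$.}
For almost every $E$ and large $k$, the spectrum of the chain is at distance at least $\rho^{\delta/100}$ from $E$ with $\mu_k$-probability at least $3/4$. This follows from the Borel--Cantelli lemma, since the chain has $O(k)$ eigenvalues. We include here the fixed prefix introduced in Step 2.

Restrict $E$ to a set $\mathcal E$ on which this holds from a fixed $k$ on, and on which $C(E)$ is bounded. Countably many such sets suffice. In each interval $I$ meeting $\mathcal E$ choose $E_I\in\mathcal E$. Let $\mu_I$ be $\mu_k$ conditioned on the set $\mathcal G$ and on the spectral condition, both taken at $E_I$.

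Let $\rho^{M'}\le s\le\rho$ and $r=\lceil\log s/\log\rho\rceil$. On $I$ the functions $x_{\mathbf w}$ are polynomials of degree $r$ up to $O(s)$. By (\ref{fr1}) at $E_I$, Lemma \ref{kak} applies to $\mu_I$ with $K=Cs^{-0.02}$. Its exceptional set has relative measure at most $C\rho^{1/400}$. For $s>\rho$, the bound (\ref{fr1}) passes directly from $E_I$ to all of $I$.

Summing over dyadic $s$ and using the Borel--Cantelli lemma in $k$, we obtain the following. For almost every $E\in\mathcal E$ and large $k$, after removing words of $\mu_I$-mass at most $\rho^{0.001}$,
\begin{equation}\label{fr2}
\mu_I\{x_{\mathbf w}(E)\in J\}\le C|J|^{0.97}\qquad\text{for }|J|\ge\rho^{M'}.
\end{equation}
At $E_I$ no words need to be removed.

\textbf{Step 2. A continuous density.}
Place six independent chains side by side. In front of them realize a tree which forms the sum
\[
\Sigma=\sum_{i=1}^3T^{m_i}(\tilde x_{2i-1}+\tilde x_{2i}),\qquad m_i\ge1,
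\]
where $\tilde x_j$ is the value of the $j$th chain seen through a path. Since $T$ has infinite order, no $T^{m_i}$ is affine, and a given point is sent to $\infty$ by at most one power of $T$. We can therefore choose the lengths of the paths so that all terms are finite when $z=E_0$ and every chain has the attracting fixed point of $\mathfrak a_0$ as its value. Prefix all chains by a large fixed power of $\mathfrak a_0$, and shrink $U_0$. Then all terms stay in small neighbourhoods of these finite values.

\begin{lemma}\label{osc}
Let $\phi$ be smooth, with $\phi''\ne0$ near the sum of two compact intervals. Let $\lambda_1,\lambda_2$ be measures of mass at most one on these intervals, giving mass at most $m$ to intervals of length $1/|t|$, where $|t|\ge1$. Then $|\iint e^{it\phi(x+y)}d\lambda_1d\lambda_2|\le Cm|t|^{1/2}$.
\end{lemma}

By this lemma, proved in Section 6, and by (\ref{fr2}), the law of $\Sigma(E)$ on the retained words has Fourier transform $O(|t|^{-1.41})$ for $|t|\le\rho^{-M'}$. This transform differs from that of $\Sigma(E_I)$ by $O(\rho^{0.001}+\rho|t|)$.

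Add to $\Sigma$ an independent variable of size $\rho^{M'/2}$ with a rescaled smooth compactly supported density. By Fourier inversion, the resulting densities $p_E$ are bounded in $C^{1/3}$, and
\begin{equation}\label{dens}
\|p_E-p_{E_I}\|_\infty\le C\rho^{2\alpha}.
\end{equation}
Since $p_{E_I}$ is a probability density on a bounded interval, it exceeds $c$ on an interval of length $c$.

\textbf{Step 3. The Cauchy law.}
Follow the tree by a path whose length is uniform on a finite set of integers of one parity. Call the resulting value $v(E)$. The rotation $T^2$ is irrational. After splitting $\mathcal E$ into countably many parts, we may therefore choose this set so that the corresponding images of the interval just found cover the circle.

The smoothed value now has a density $\tilde p_E$ with respect to $\pi_E$. It satisfies the same estimates as $p_E$, and $\tilde p_{E_I}\ge c$ everywhere. Reweight the law by $1/\tilde p_{E_I}(v(E_I))$ and normalize. The new law still depends only on $I$. The point $v(E_I)$ is within $C\rho$ of the smoothed value at $E$, so by (\ref{dens}) the new density is $1+O(\rho^{2\alpha})$ uniformly. Hence, on an event of probability $1-O(\rho^{2\alpha})$, the value $v(E)$ is within $C\rho^{M'/2}$ of a variable whose conditional law is exactly $\pi_E$.

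\textbf{Step 4. The filling.}
Put two independent copies of this construction side by side in a box $\Lambda_k$. Choose the attachment uniformly and independently. Join the two outputs to the two roots by edge-disjoint paths in the idle outer layers, using different signal vectors. These paths act by powers of $T$, which are rotations preserving $\pi_E$. This proves (a).

Apart from the $12k$ random segments, the box has a bounded number of blocks. So Lemma \ref{letters}(i) gives $Q_{k,I}\le Ce^{12\epsilon hk}\Prb\le\rho^{-\delta}\Prb$.

For (b), say that a matrix $K$ with distinguished vector $o$ has constant $\Theta\ge1$ if $\|\varphi\|\le\Theta(\|(K-E)\varphi\|+|\varphi(o)|)$ for all $\varphi$. We use three facts.
\begin{itemize}
\item Adding a path of length $l$ multiplies $\Theta$ by at most $Cl^2$. Indeed, the equation can be solved along the path, and the powers of $T$ are bounded.
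\item If the value is bounded, then $\|(K-E)^{-1}\|\le C\Theta^2$. Indeed, $\|(K-E)^{-1}o\|\le C\Theta$, and this bounds $\varphi(o)$ in terms of $(K-E)\varphi$.
\item Joining at a new vertex at most three matrices with resolvents bounded by $\Theta$ gives constant $C\Theta$.
\end{itemize}
The chains have resolvents $O(\rho^{-\delta/100})$ on $I$. So the two outputs, with their final paths, have constant $Ck^2\rho^{-\delta/25}$. The rest of the core has spectrum in $\{0,\pm1\}$. This proves (b). \qed

\subsection{Observation from the roots}
From now on $\beta=\alpha/(2d(d+1))$ and $\delta=\beta/20$, and $M$ will be chosen in Section 5. Fix $E$ and a scheme as in Proposition \ref{cauchy}. Put $Q=Q_{k,I}$ and $w=\rho^\beta$.

Given $H$, \emph{mark} each translate of each $\Lambda_k$ independently, with probability $w\,dQ/d\Prb$ evaluated at its blocks. For a marked box, sample also its soundness and its variables $\xi_j$ from their conditional law. Each translate is marked with probability $w$. Moreover,
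\begin{equation}\label{theta}
\Prb\{x\text{ lies in a marked box of size }k\mid H\}\le\vartheta:=Ck\rho^{\beta-\delta}.
\end{equation}

Two different boxes which share a block cannot both carry fillings. Indeed, in a boundary block the corner has constant row sums and non-constant column sums, so it is neither regular nor a boundary block of the opposite orientation. Consequently, given all the marks and the blocks outside the marked boxes, the fillings are independent with their laws $Q$.

Let $\cP_k$ be the set of roots of the sound marked boxes of size $k$, and let $\cK_k$ be the sum of their cores. To \emph{open} $\cP_k$ means to compress $H$ to $\cK_k^\perp$ and to add the potential $\zeta$ at these roots. Given the resulting operator, the $\xi_j$ are independent with law $\pi_E$.

We need a Wegner estimate at almost every energy. Sum the expected eigenvalue counting measures of $H_{B_R}$ with weights $R^{-d-2}$. This gives a finite measure, whose maximal function is finite almost everywhere. Hence for almost every $E$
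\begin{equation}\label{weg}
\Prb\{\|(H_{B_R}-E)^{-1}\|>t\}\le CR^{d+2}/t\qquad\text{for all }R,t .
\end{equation}

\begin{proposition}\label{obs}
Let $L=w^{-d-1}$. For almost every $E$, with probability tending to one as $k\to\infty$, every $\psi\perp\cK_k$ satisfies
\begin{equation}\label{good}
\|\psi\|_{B_{L/4}}\le\rho^{-C_*}\big(\|(H-E)\psi\|_{B_L}+\|\psi\|_{\cP_k\cap B_L}\big).
\end{equation}
\end{proposition}

The proof uses a sample compression argument in the manner of \cite{Cl}. The following lemma is proved in Section 6.

\begin{lemma}\label{sample}
Let $\mathsf A$ be a real $N\times N$ matrix with $\|\mathsf A^{-1}\|\le t$, and let some disjoint groups of indices be given. Let $\mathcal Y$ be a random set which misses any fixed set meeting $r$ groups with probability at most $e^{-\kappa r}$. With probability at least $1-2/N$, for every set $J$ of $m\ge1$ indices there are at most $5m\kappa^{-1}\log N$ exceptional groups such that
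\[
|\varphi_x|\le m\max_{y\in\mathcal Y\setminus J}|\varphi_y|+2mt\|\mathsf A\varphi\|_{J^c}
\]
for all $\varphi$ and all $x\notin J$ in the other groups.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{obs}]
Divide the translates of $\Lambda_k$ into $O(k)$ periodic families, in each of which the sets $\Lambda\cup\partial\Lambda$ are disjoint. For each family we define two comparison operators.

The operator $H^{(1)}$ is obtained from $H$ as follows. In each marked box of the family, set to zero all couplings within $\bigoplus_{z\in\Lambda}V$, and replace $Y=\{i\}$ by $Y=\emptyset$. Given the marks of the family, $H^{(1)}$ is independent of their attachments.

The operator $H^{(2)}$ is obtained by resampling the blocks of the marked boxes of the family from the law $(\Prb-wQ)/(1-w)$. It is independent of the marks of the family.

The laws of both operators depend on $E$ only through $I$. Their compressions to $B_L$ have at most $\rho^{-1/4}$ eigenvalues. Hence the probability of an eigenvalue within $\rho^2$ of $E$ has integral $O(\rho^{3/4})$ over $E$. By the Borel--Cantelli lemma, for almost every $E$, with probability tending to one all these compressions have resolvent at most $\rho^{-2}$. The same holds for $H_{B_L}$ by (\ref{weg}). It also holds for the compression of a filling to $\bigoplus_{z\in\Lambda}V^\perp$, which is a deterministic matrix. Since $L^d\rho^\alpha\to0$, we may assume that all marked boxes meeting $B_L$ are sound.

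\emph{Claim.} Let $D=k^{C_*}/w$. With probability tending to one, for every set $J$ of $m\geq 1$ sites there is a set $J'$ of at most $Dm$ sites such that
\begin{equation}\label{claim}
\|\varphi\|_{J'^c}\le\rho^{-C_*}\big(\|(H-E)\varphi\|_{J^c}+\|\varphi\|_{\cP_k}\big)
\end{equation}
for all $\varphi\perp\cK_k$ supported in $B_{L/2}$.

Call a quantity \emph{controlled} if it obeys a bound of this form. Fix a family. Let $J_1$ be the union of $J$ and of those sets $\Lambda\cup\partial\Lambda$ of marked boxes of the family which meet $J$. For any other marked box, with attachment $(y,i)$, the equation at the root $\theta_e$ controls $\varphi(y)_i$. The vector $(H-H^{(1)})\varphi$ involves only these coordinates and the values at the roots. So $(H^{(1)}-E)\varphi$ is controlled outside $J_1$.

Apply Lemma \ref{sample} to $H^{(1)}_{B_L}-E$. The groups are the coordinates in the sets $\partial\Lambda$ of the marked boxes, $\mathcal Y$ is the set of attachments, and $\kappa=c/k$. We find that $\varphi$ is controlled on $\partial\Lambda$ for all marked boxes but $mk^{C_*}$. It is then controlled on $\Lambda$ as well. Indeed, it vanishes on the core, and the equation determines it on the stubs and on $\bigoplus V^\perp$ from its values on $\partial\Lambda$.

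Add the sets $\Lambda\cup\partial\Lambda$ of the exceptional boxes to $J_1$, obtaining $J_2$. Let $\tilde\varphi$ be $\varphi$ set to zero on all marked boxes of the family. Then $(H^{(2)}-E)\tilde\varphi$ is controlled outside $J_2$. Apply Lemma \ref{sample} to $H^{(2)}_{B_L}-E$. Now the groups are all boxes of the family inside $B_L$, $\mathcal Y$ consists of the marked ones, and $\kappa=w$. Thus $\varphi$ is controlled on all boxes of the family but $mk^{C_*}/w$. The families together cover every site, and the claim follows.

We apply the claim $d$ times. Start with $\varphi_0=1_{B_{L/2}}\psi$. The vector $(H-E)\varphi_0$ is bounded by $\|(H-E)\psi\|_{B_L}$ outside a boundary layer $J_0$ of $CL^{d-1}$ sites.

Given $\varphi_j$ and $J_j$, shrink the ball by at most $L/(5d)$, so that the layer on both sides of its new boundary contains at most $CD|J_j|/L$ sites of $J_j'$. Let $\varphi_{j+1}$ be $\psi$ cut off to this ball. By (\ref{claim}), $(H-E)\varphi_{j+1}$ is bounded by the right side of (\ref{good}), with a larger $C_*$, outside a set $J_{j+1}$ of at most $CD|J_j|/L$ sites.

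Since $CL^{d-1}(CD/L)^d<1$, some $J_j$ with $j\le d$ is empty. Applying $(H_{B_L}-E)^{-1}$ to $(H-E)\varphi_j$ gives (\ref{good}).
\end{proof}

\subsection{Absorption of waves}
Let $H^o$ be $H$ with $\cP_k$ open. We allow further open roots: either the set $\cP_{k'}$ for one $k'>k$, or one coordinate vector at the origin, when the origin is not in a marked box of size $k$. Vectors are extended by zero to the removed cores.

\begin{proposition}\label{decay}
There is $C_0$ such that the following holds for large $k$, with $\ell=\rho^{-C_0}$. For every site $x$ and $R\ge\ell$, with probability at least $1-R^{-q}$, all $\psi$ and $0<\eta\le1$ satisfy
\[
\|\psi(x)\|\le e^{-\sqrt R}\,\|\Gamma^{1/2}\psi\|_{B_R(x)}+R^{C_0}\|(H^o-E-i\eta)\psi\|_{B_R(x)} .
\]
\end{proposition}
\begin{proof}
Let $F$ denote the last norm. The vector $(H-E)\psi$ differs from $(H^o-E-i\eta)\psi$ by terms which are bounded locally by $C|\Gamma^{1/2}\psi|$.

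Tile $\Z^d$ by cubes of side $L/10$. Call a cube good if (\ref{good}) holds around its centre. These events have a finite range of dependence on the lattice of cubes, and their probability tends to one. Let the distance from $x$ to a cube be the least number of good cubes on a path of touching cubes leading to it. By counting paths, with probability at least $1-Ce^{-cR/L}$ this distance exceeds $cR/L$ outside $B_{R/2}(x)$. By (\ref{weg}) we may also assume that $\|(H_{B_R(x)}-E)^{-1}\|\le R^{2q}$.

For $1\le j\le cR/L$, let $D_j$ be the union of the cubes at distance at most $30j$. Put $A_j=\|\Gamma^{1/2}\psi\|^2_{D_j}$. Each edge leaving $D_j$ enters a good cube, and the $L$-ball around that cube lies in $D_{j+1}\setminus D_{j-1}$. So, if $\partial_j$ is the set of endpoints of these edges,
\[
\|\psi\|_{\partial_j}^2\le\Theta\,(A_{j+1}-A_{j-1}+F^2),\qquad \Theta=\rho^{-C_*}.
\]
Applying the resolvent of $H_{B_R(x)}$ to $(H-E)1_{D_j}\psi$, we get
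\begin{equation}\label{inner}
\|\psi\|_{D_j}\le CR^{2q}\Theta^{1/2}\big(F+A_{j+1}^{1/2}\big).
\end{equation}
The imaginary part of $\langle1_{D_j}\psi,(H^o-E-i\eta)\psi\rangle$ gives $A_j\le C\|\psi\|_{\partial_j}^2+F\|\psi\|_{D_j}$. Taking $\ell\ge(L\Theta)^3$, we obtain
\[
A_{j-1}\le C\Theta(A_{j+1}-A_{j-1})+\tfrac12A_{j+1}+R^{C_*}F^2 .
\]
Thus $A_{j-1}\le(1-c/\Theta)A_{j+1}+R^{C_*}F^2$. Iterate this $cR/L$ times and use (\ref{inner}) with $j=2$.
\end{proof}

We record three consequences. Let $G=(H^o-E-i\eta)^{-1}$. For a basis vector $a$ we write $Ga$ for the corresponding column.

First, let $a,b$ be ports at sites $x,y$. Apply Proposition \ref{decay} at $y$, with $R=|x-y|/2$, to $\sqrt{\gamma_a}\,Ga$. By (\ref{ward}), the sum of $P_{ab}$ over the ports at $x$ and $y$ has expectation at most
\begin{equation}\label{tail}
C|x-y|^{-q}\qquad\text{if }|x-y|\ge3\ell .
\end{equation}

Second, $\|\Gamma^{1/2}Ga\|^2\le|G_{aa}|$. The proposition at $x$ with $R=\ell$ therefore bounds $|G_{aa}|$ by $C\ell^{C_0}$. Apply it then at all other sites. With probability at least $1-C\ell^{d-q}$, all basis vectors $a$ at $x$ satisfy
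\begin{equation}\label{col}
\|Ga\|\le\ell^{C_1},\qquad\|Ga\|_{B_{3\ell}(x)^c}\le\ell^{-q}.
\end{equation}

Third, put $C_2=2C_1+q$.

\begin{lemma}\label{comp}
Let $\eta\le\ell^{-C_2}$, let $f$ have finite support, and let $G',\cD'$ belong to another system. Suppose that for each $x$ near which $f$ is not constant, that is, not constant on $B_{3\ell}(x)$, the following holds with probability at least $1-C\ell^{d-q}$. All open roots $a$ at $x$ and $b$ in $B_{3\ell}(x)$ of the first system are open roots of the second, and $|G_{ab}-G'_{ab}|\le C\ell^{d-q}$. Then
\[
\E\cD(f)\le\E\cD'(f)+C\ell^{-1}\|\nabla f\|^2 .
\]
\end{lemma}
\begin{proof}
We have $\sum_x(f(x+z)-f(x))^2\le C|z|^2\|\nabla f\|^2$. Pairs of ports at distance at least $3\ell$ are covered by (\ref{tail}). For closer pairs at different sites, $\E(P_{ab}-P'_{ab})_+\le C\ell^{d-q}$. This follows from the hypothesis if both ports have strength $\gamma$, and from (\ref{col}) otherwise. Finally, $\ell^{d+2}\ell^{d-q}\le\ell^{-1}$.
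\end{proof}

\section{Proof of the main theorems}
Choose an integer $A=A(d)$ so large that $A\beta>2qC_0$. Then choose $M=M(d)$ with $M/3\ge 4AC_0C_2$. This fixes $W_0$. Let $k_j=A^jk_0$ with $k_0$ large, and write $\rho_j,\ell_j,\cP_j$ for the objects of size $k_j$. Thus $\rho_{j+1}=\rho_j^A$.

\subsection{Restoring the cores}
Fix $j$ and write $\rho=\rho_j$, $\cK=\cK_{k_j}$, $\cH'=\cK^\perp$. Keep any further open roots, as allowed in Section 4.5, and consider three resolvents:
\begin{itemize}
\item $G^\xi$ acts on $\cH'$, with $\cP_j$ closed by the variables $\xi$;
\item $\widetilde G$ has the cores $\cK$ restored, with $-i\eta$ acting only on $\cH'$;
\item $G$ has the cores restored, with $-i\eta$ acting everywhere.
\end{itemize}
The last one does not depend on the marks of size $k_j$. We have
\begin{equation}\label{res}
G-\widetilde G=i\eta\,G1_\cK\widetilde G=i\eta\,\widetilde G1_\cK G .
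\end{equation}
The equation at a root expresses $\psi(o_i)$ through values in $\cH'$. So Proposition \ref{cauchy}(b) gives
\[
\|1_\cK\psi\|\le C\rho^{-\delta}\big(\|1_{\cH'}\psi\|+\|\widetilde G^{-1}\psi\|\big).
\]
Together with the Ward identity this shows that $\widetilde G$ exists and that
\begin{equation}\label{tilde}
\|\widetilde G\|\le C\rho^{-2\delta}\eta^{-1},\qquad
\|1_\cK\widetilde Ga\|\le C\rho^{-\delta}\eta^{-1/2}\quad\text{for an open root }a.
\end{equation}

The compression $G^v$ of $\widetilde G$ to $\cH'$ is the resolvent with the potentials $v$ in place of $\xi$. By the equation at the roots, $(1+|v|)1_{\cP_j}G^v$ and $(1+|\xi|)1_{\cP_j}G^\xi$ have norms at most $C/\eta$. Since $\operatorname{ch}(v,\xi)\le\rho^M$, the resolvent identity gives
\begin{equation}\label{vxi}
\|G^v-G^\xi\|\le C\rho^M\eta^{-2}\le C\eta\qquad\text{if }\eta\ge\rho^{M/3}.
\end{equation}

\subsection{The bound on the Dirichlet forms}
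Let $\sigma_j$ be the least number such that the system with only $\cP_j$ open satisfies $\E\cD(f)\le\sigma_j\|\nabla f\|^2$ for all finitely supported $f$ and all $\eta\le\ell_j^{-C_2}$. It is finite by (\ref{tail}).

\begin{lemma}\label{sigma}
$\sigma_{j+1}\le\sigma_j+C/\ell_j$. In particular, $\sup_j\sigma_j<\infty$.
\end{lemma}
\begin{proof}
Let $\eta=\rho_j^{M/3}\le\ell_{j+1}^{-4C_2}$. We make four comparisons.

(1) Starting from the system with $\cP_j$ open, open $\cP_{j+1}$ as well. By the choice of $A$, with probability at least $1-C\ell_j^{d-q}$ no marked box of size $k_{j+1}$ meets $B_{10\ell_j}(x)$. A column of the new resolvent at an open root solves the old equation up to a source supported in these boxes. By (\ref{ward}) this source has norm at most $C$. By (\ref{col}), the entries in Lemma \ref{comp} change by at most $C\ell_j^{-q}$. So the new form has expectation at most $(\sigma_j+C/\ell_j)\|\nabla f\|^2$.

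(2) Close $\cP_j$ with the variables $\xi$. By Lemma \ref{close} the expectation does not increase.

(3) Restore the cores of size $k_j$. We obtain the system with only $\cP_{j+1}$ open, to which (\ref{col}) applies with $\ell_{j+1}$. By (\ref{res})--(\ref{vxi}), the entries between its open roots change by at most
\[
C\eta+C\ell_{j+1}^{C_1}\rho_j^{-\delta}\eta^{1/2}\le C\ell_{j+1}^{-q},
\]
outside an event of probability $C\ell_{j+1}^{d-q}$. Lemma \ref{comp} applies again.

(4) Replace $\eta$ by any $\eta'\le\ell_{j+1}^{-C_2}$. By (\ref{col}), outside such an event the entries change by at most $|\eta-\eta'|\ell_{j+1}^{2C_1}\le\ell_{j+1}^{-q}$. Lemma \ref{comp} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
For $\eta$ bounded away from zero the claim follows from the Combes--Thomas estimate. For small $\eta$, choose $j$ with $\rho_j^{M/3}\le\eta\le\ell_j^{-C_2}$; the choice of $M$ makes this possible. Close all of $\cP_j$. Only ports of strength $\eta$ remain, so Lemmas \ref{close} and \ref{sigma} give
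\[
2\eta^2\,\E\|[G^\xi,f]\|_{\HS}^2\le C\|\nabla f\|^2 .
\]
We have $[G^\xi,f]=-G^\xi[H,f]G^\xi$, the same identity for $G^v$, and $\|[H,f]\|_{\HS}\le C\|\nabla f\|$. By (\ref{vxi}), the last bound therefore holds for $G^v$ too.

Now let $G=(H-E-i\eta)^{-1}$ and $Z=[G,f]$. By (\ref{res}),
\[
[\widetilde G,f]=(1-i\eta\widetilde G1_\cK)\,Z\,(1-i\eta1_\cK\widetilde G).
\]
Since $Z^T=-Z$, it follows from (\ref{tilde}) that
\[
\|[G^v,f]-Z\|_{\HS}\le C\rho^{-4\delta}\|Z1_\cK\|_{\HS}.
\]
The operator $Z$ depends only on $H$. So by (\ref{theta}), $\E\|Z1_\cK\|_{\HS}^2\le\vartheta\,\E\|Z\|_{\HS}^2$. As $\rho^{-8\delta}\vartheta\to0$, we conclude that $\eta^2\E\|Z\|^2_{\HS}\le C\|\nabla f\|^2$. By translation invariance this reads
\[
\eta^2\sum_z\E\|G_{0z}\|_{\HS}^2\sum_x\big(f(x+z)-f(x)\big)^2\le C\|\nabla f\|^2 .
\]
Take $f(x)=\phi(x/R)$ with a smooth radial bump function $\phi$, and let $R\to\infty$. By Fatou's lemma, $\eta^2\sum_z|z|^2\,\E\|G_{0z}\|^2_{\HS}\le C$. \qed

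\subsection{Proof of Theorem \ref{t2}}
Let $d=2$. Let $e$ be a coordinate vector at the origin and $g(z)=\langle e,(H-z)^{-1}e\rangle$. We may assume that $g(E+i0)$ exists and is finite almost surely. Take $\eta=\rho_j^{M/3}$ and $\ell=\ell_j$. Discard the event, of probability at most $\vartheta$, that the origin lies in a marked box of size $k_j$.

Choose $0\le f\le1$ equal to one on $B_{20\ell}$ and to zero outside $B_{\ell^2}$, and logarithmic in between. Then $\|\nabla f\|^2\le C/\log\ell$. Open $\cP_j$ and $e$. As in step (1) of Lemma \ref{sigma}, the root $e$ has a negligible effect where $f$ varies. Hence $\E\cD(f)\le C/\log\ell$.

Let $F$ equal $f$ on the ports of strength $\gamma$, and zero on those of strength $\eta$. By (\ref{col}),
\[
\E\cD(F)\le\E\cD(f)+\E\sum_{a\text{ open},\ a\in B_{\ell^2}}\min\big(1,4\eta\|Ga\|^2\big)\le\frac{C}{\log\ell}.
\]
Now close all of $\cP_j$. The form becomes $1-|S_{ee}|^2$, where $S_{ee}=1+2i\gamma G^\xi_{ee}$. By Lemma \ref{close}, its expectation tends to zero as $j\to\infty$.

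Let $G$ be the resolvent with the cores restored and $e$ open. It depends only on $H$, so $\E\|1_\cK Ge\|^2\le C\vartheta/\eta$ by (\ref{ward}) and (\ref{theta}). By (\ref{res})--(\ref{vxi}),
\[
\E|G_{ee}-G^\xi_{ee}|\le C\eta+C\rho_j^{-\delta}\vartheta^{1/2}\to0 .
\]
Since $G_{ee}=g/(1+\zeta g)$, we obtain
\[
\frac{4\gamma\operatorname{Im}g(E+i\eta)}{|1+\zeta g(E+i\eta)|^2}=1-|1+2i\gamma G_{ee}|^2\to0
\]
in probability. Thus $\operatorname{Im}g(E+i0)=0$ almost surely, for almost every $E\in(-2,2)$. By Fubini's theorem, the spectral measure of $e$ is almost surely singular on $(-2,2)$. By translation invariance, the same holds for every coordinate vector. \qed

\section{Auxiliary results}
\textbf{Proof of Lemma \ref{reg}.}
Let $r=n/n_0$. For each atom $a$ choose an integer $r_a=r\nu(a)+O(1)$, with $\sum r_a=r$. We count the $r\times r$ matrices containing each $a$ exactly $r_a$ times in every row and column.

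There are at least $(r!)^{2r}r^{-r^2}$ Latin squares of order $r$. By Bregman's bound, an $m$-regular bipartite graph on $r+r$ vertices has at most $\prod_{i\le m}(i!)^{r/i}$ ordered decompositions into perfect matchings. For both facts see \cite[Chapters 11 and 17]{vLW}. Replacing $r_a$ symbols of a Latin square by $a$, we get at least
\[
\Big(r!\Big/\prod_a r_a!\Big)^re^{-O(r\log^2r)}
\]
such matrices. So an i.i.d.\ matrix is of this kind with probability $e^{-O(r\log^2r)}$.

Cut the $n\times n$ corner into $r\times r$ pieces. On the three central cyclic diagonals of pieces prescribe the checkerboard pattern of $a_\pm$. Require the other pieces to be of the above kind. This gives regular matrices, symmetric or not, with probability at least $\exp(-C(\nu)W^2/n_0-o(W^2))$.

For invertibility, put $u_l=e_l-e_{l+1}$ for $l<n$, where $e_l$ are the coordinate vectors. These form a basis of $V$. Let $\varpi$ be the permutation of $\{1,\dots,n-1\}$ which repeats the pattern $(2,4,1,3)$ and ends with the pattern $(2,4,6,1,3,5,7)$. The supports of the matrices $u_lu_{\varpi(l)}^T$ are disjoint $2\times2$ squares inside the checkerboard. Exchanging $a_+$ and $a_-$ in such a square adds $\pm2\tau u_lu_{\varpi(l)}^T$ and preserves regularity.

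The determinant on $V$ is a multi-affine function of the $n-1$ exchange variables, with non-zero top coefficient. So some choice of exchanges makes the matrix invertible. This modification is injective and preserves probabilities.

The trace of $B^TB$ is determined by the number of occurrences of each atom. The matrix $B^TB$ determines the Gram matrix of the corner, which has rank at least $n-1$. Given the previous columns, the $i$th column must then lie in an affine subspace of codimension at least $i-2$. This has probability at most $(\max_a\nu(a))^{i-2}$. Multiplying over $i$ and dividing by $e^{-\epsilon_1W^2}$ gives the last claim. \qed

\medskip
\textbf{Proof of Lemma \ref{gen}.}
Let $\mathbf G$ be the real Zariski closure of the group generated by the ratios $B'B^{-1}$ of possible values of $B$. Permuting rows preserves the possible values, so $\mathbf G$ contains the symmetric group $\mathfrak S_n$. We first show that $\mathbf G\supset SO(V)$.

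The Lie algebra $\mathfrak g$ of $\mathbf G$ is an $\mathfrak S_n$-submodule of $\operatorname{Sym}^2V\oplus\Lambda^2V$. The module $\Lambda^2V$ is irreducible and does not occur in $\operatorname{Sym}^2V$. So either $\mathfrak g\supset\mathfrak{so}(V)$, or $\mathfrak g$ consists of symmetric matrices.

In the second case these matrices commute, since their commutators are antisymmetric. Their joint eigenspaces, fewer than $n$ in number, are permuted by $\mathfrak S_n$, and hence are fixed by the alternating group. That group acts irreducibly on $V$, so $\mathfrak g$ is scalar. Then $\mathbf G$ is finite modulo scalars and preserves a scalar product up to factors. By $\mathfrak S_n$-invariance this is the standard scalar product. So all values of $B^TB$ are proportional, which contradicts Lemma \ref{reg} for large $W$.

The rest is Furstenberg's minimal dimension argument \cite{Fu}. Suppose that the lemma fails. Take a limit, along a suitable ultrafilter, of the Ces\`aro averages of the laws of $\phi^{(j)}$. We get a finitely additive stationary probability measure which charges one of the finitely many quadrics in the definition of genericity.

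Consider the irreducible varieties of positive mass and of least dimension. Two different ones intersect in a null set, so the maximal mass is attained, by finitely many of them. By stationarity, each step of the walk permutes these. Their union meets the orbit of $\phi^{(1)}$ and is invariant, so it contains the whole orbit. Hence the charged quadric contains one of these varieties.

This variety is invariant under the connected group $SO(V)^{\Omega_0}$, and it contains a point with all $\phi_x\ne0$. Thus every form $|B_x\phi|^2-|B'_x\phi|^2$ in the equation of the quadric is constant on a sphere, and so is a multiple of $|\phi|^2$. This is a contradiction. \qed

\medskip
\textbf{Proof of Lemma \ref{kak}.}
We may assume $Ks\le1$. Put $N=\lceil1/(Ks)\rceil$. Round the coefficients to a grid of mesh $s$, and order the grid so that dyadic cubes are intervals. Take the $N$ points at the $\lambda$-quantiles $(\omega+i)/N$, $0\le i<N$, with $\omega$ uniform in $[0,1)$. The average of their empirical measure is the rounded $\lambda$.

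A dyadic cube of mass $m$ receives at most $Nm+1$ of these points. So a ball of radius $t\ge s$ receives at most $Ct/s$. Split the points into boundedly many sets to which (\ref{zahl}) applies, and average over $\omega$. For $D(E,y)=\lambda\{f:|f(E)-y|\le2s\}$ we get
\[
\iint D^{1+1/r}\,dE\,dy\le Cs^{1-2\varepsilon}(Ks)^{1/r}.
\]
If $|y-f(E)|\le s$, then $D(E,y)\ge\lambda\{f':|f'(E)-f(E)|\le s\}$. Therefore
\[
\iint\lambda\{f':|f'(E)-f(E)|\le s\}^{1/r}\,dE\,\lambda(df)\le Cs^{-2\varepsilon}(Ks)^{1/r}.
\]
Markov's inequality with $\varepsilon=1/(400r)$ gives the claim. \qed

\medskip
\textbf{Proof of Lemma \ref{osc}.}
Let $F(x)=\int e^{it\phi(x+y)}\lambda_2(dy)$, and let $\chi$ be a smooth cutoff equal to one near the first interval. The Sobolev inequality on intervals of length $1/|t|$ gives
\[
\int|F|^2d\lambda_1\le Cm|t|\int\chi\,\big(|F|^2+t^{-2}|F'|^2\big)dx .
\]
Expand the squares. The phase $\phi(x+y)-\phi(x+y')$ has $x$-derivative of order $|y-y'|$, and its higher derivatives are $O(|y-y'|)$. Two integrations by parts bound the last integral by
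\[
C\iint(1+|t||y-y'|)^{-2}\lambda_2(dy)\lambda_2(dy')\le Cm .
\]
The Cauchy--Schwarz inequality finishes the proof. \qed

\medskip
\textbf{Proof of Lemma \ref{sample}.}
Let $g_x$ be the $x$th row of $\mathsf A^{-1}$, restricted to the columns in $J$. For a set $J_*$ of at most $m$ indices, let $\mathcal U(J,J_*)$ be the set of $x\notin J$ such that $g_x$ is not a combination of the $g_y$, $y\in J_*$, with coefficients in $[-1,1]$.

For given $m$ there are at most $N^{2m+1}$ pairs $(J,J_*)$. By a union bound, with probability at least $1-2/N$ the set $\mathcal Y$ hits every $\mathcal U(J,J_*)$ which meets more than $5m\kappa^{-1}\log N$ groups.

Given $J$, choose $J_*\subset\mathcal Y\setminus J$ so that the $g_y$, $y\in J_*$, form a basis of maximal volume for the span of $\{g_y:y\in\mathcal Y\setminus J\}$. By Cramer's rule, $\mathcal Y$ misses $\mathcal U(J,J_*)$. So this set meets at most $5m\kappa^{-1}\log N$ groups, and we declare them exceptional.

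For every $x$, the number $\varphi_x$ differs from $g_x\cdot(\mathsf A\varphi)|_J$ by at most $t\|\mathsf A\varphi\|_{J^c}$. Using this for a non-exceptional $x$ and for all $y\in J_*$ gives the stated bound. \qed

\end{document}
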